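\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}

\newcommand\CC{{\mathbb C}}
\newcommand\FF{{\mathbb F}}
\newcommand\TT{{\mathbb T}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\QQ{{\mathbb Q}}
\newcommand\PP{{\mathbb P}}
\newcommand\GL{\mathrm{GL}}
\newcommand\Spin{\operatorname{Spin}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\Sq{\operatorname{Sq}}
\newcommand\CH{\operatorname{CH}}
\newcommand\lin{\operatorname{lin}}
\newcommand\quot{/\!\!/}
\newcommand\bangle[1]{\langle #1 \rangle}

\begin{document}

\title{On Fano manifolds with non-algebraic classes of degree four}
\author{Claude}
\date{Autonomous unpublished manuscript}

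\begin{abstract}
We construct Fano manifolds as complete intersections in quotients of
a vector space by a reductive group of type $D_4$. This gives, in
every dimension at least twelve, a deformation family of Fano
manifolds all members of which violate the integral Hodge conjecture
for cycles of codimension two. For almost all primes $p$, it also
gives smooth Fano varieties over $\overline{\FF}_p$ violating the
integral Tate conjecture in codimension two.
\end{abstract}

\maketitle

\section{Introduction}

This article is about algebraic cycles of codimension two on Fano
manifolds. A \emph{Fano manifold} is a smooth complex projective
variety with ample anticanonical divisor. For any smooth complex
projective variety $X$, one writes $Z^4(X)$ for the group of integral
Hodge classes in $H^4(X,\ZZ)$ modulo the classes of algebraic cycles.
The \emph{integral Hodge conjecture in degree four} is the statement
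$Z^4(X)=0$. The group $Z^4(X)$ is a birational invariant~\cite{SoVo},
and for Fano manifolds it equals the unramified cohomology group
$H^3_{\mathrm{nr}}(X,\QQ/\ZZ)$, see~\cite{CTVo}. It is thus the
obstruction to rationality that comes next after the Brauer group.

Non-algebraic integral Hodge classes have been known since the work of
Atiyah and Hirzebruch~\cite{AtHi}; see also the degeneration method
of~\cite{Ko1} and the work on classifying spaces in~\cite{To,PiYa}.
Voisin asked whether $Z^4(X)$ vanishes for rationally
connected~$X$~\cite{Vo2}. It does for threefolds~\cite{Vo1}, for cubic
fourfolds~\cite{Vo2} and for Gushel--Mukai fourfolds~\cite{Pe}. The
counterexamples of Colliot-Th\'el\`ene and Voisin~\cite{CTVo}, based
on~\cite{CTOj}, and those of Schreieder~\cite{Sch} are smooth models
of special quadric bundles, and these constructions do not control the
canonical class. Ottem and Rennemo~\cite{OtRe} found the first Fano
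manifolds with non-trivial Brauer group. From these, Scavia and
Suzuki~\cite{ScSu} obtain non-algebraic classes on Fano varieties over
finite fields, where the obstruction disappears over the algebraic
closure.

Fano manifolds are classified by deformation families. We ask whether
the integral Hodge conjecture in degree four can fail throughout such
a family, and whether its $\ell$-adic counterpart, the integral Tate
conjecture, can fail for a smooth Fano variety over the algebraic
closure of a finite field. Both turn out to happen.

We describe the smallest of our examples. The group $G=\Spin(8)$ acts
on its vector representation $V$ and on a half spin representation
$S$, both of dimension eight. Adjoining the scalars of $V$ and of $S$
gives a group $H$ of dimension $30$ with character group $\ZZ^2$,
acting on
$$
\bar Y \ = \ V^{7}\oplus S .
$$
The scalar products of the seven vectors are semiinvariants of degree
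$(1,0)$. A spinor defines an alternating four-form on $V$, and its
values on the vectors are semiinvariants of degree $(2,1)$. The
character $(3,1)$, which lies between these two, defines a projective
quotient $Y$ of dimension $34$ with anticanonical class $(28,4)$. The
points of $Y$ over which $H$ does not act freely form a set of
dimension at most $21$, so $22$ general equations avoid them. We take
$19$ equations of degree $(1,0)$ and three of degree $(2,1)$. They
define a smooth variety $X\subseteq Y$ of dimension twelve with
anticanonical class
$$
(28,4)-19\cdot(1,0)-3\cdot(2,1) \ = \ (3,1).
$$
So $X$ is Fano. Moreover, $X$ carries a principal $H$-bundle, and a
Steenrod square shows that one of its characteristic classes is not
algebraic.

Construction~\ref{constr:X} does the same for any number $m\ge 7$ of
vectors and leads to the following.

\begin{theorem}
\label{thm:main}
For every $n\ge 12$ divisible by four, there is an $n$-dimensional
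Fano manifold $X$ of Picard number two with
$$
H^3(X,\ZZ) \ = \ 0,
\qquad
H^4(X,\ZZ) \ \cong \ \ZZ^4,
\qquad
Z^4(X) \ \cong \ \ZZ/2\ZZ ,
$$
such that every smooth complex projective variety homotopy equivalent
to $X$ violates the integral Hodge conjecture in degree four.
\end{theorem}

Taking products, we reach the remaining dimensions and larger groups.

\begin{theorem}
\label{thm:families}
Let $r\ge 1$ and $n\ge 12r$. Then there is an $n$-dimensional Fano
manifold such that, for every smooth projective variety $X'$
deformation equivalent to it, the Brauer group of $X'$ vanishes and
$$
Z^4(X') \ \cong \ H^3_{\mathrm{nr}}(X',\QQ/\ZZ)
$$
maps onto $(\ZZ/2\ZZ)^r$. In particular, no such $X'$ is stably
rational.
\end{theorem}

For a smooth projective variety over $\overline{\QQ}$ or
$\overline{\FF}_p$, the integral Tate conjecture asserts that every
integral $\ell$-adic class fixed by an open subgroup of the Galois
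group is a $\ZZ_\ell$-linear combination of cycle classes.

\begin{theorem}
\label{thm:tate}
Let $n\ge 12$. For $k=\overline{\QQ}$, and for $k=\overline{\FF}_p$
with $p$ outside a finite set of primes, there is a smooth Fano
variety $X_k$ of dimension $n$ over $k$ such that the image of
$$
\CH^2(X_k)\otimes\ZZ_2 \ \to \ H^4_{\text{\rm \'et}}(X_k,\ZZ_2(2))
$$
has index two and the target is fixed by an open subgroup of the
Galois group. Thus $X_k$ violates the integral Tate conjecture in
codimension two.
\end{theorem}

Approximating a classifying space by complete intersections that avoid
the non-free locus of a quotient is the method of Godeaux and Serre,
as used in~\cite{AtHi,To}. Pirutka and Yagita~\cite{PiYa} applied it
to the degree four class of a simply connected group. The idea that
such an approximation can be Fano, and the use of the Lefschetz
theorem of Goresky and MacPherson to compute its cohomology, are due
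to Ottem and Rennemo~\cite{OtRe}. They work with
$\mathrm{GO}(4)^\circ$, whose classifying space has only algebraic
classes in degree four~\cite{ScSu}. Two things are added here. The
spinor removes the isotropy groups with the largest fixed sets, in the
way a framing does for quiver moduli~\cite{EnRe}; see
Lemma~\ref{lem:isotropy}. Mixing equations of two degrees then places
the anticanonical class in the ample cone; see Remark~\ref{rem:three}.

\tableofcontents

\section{Background on spinors, quotients and cycle classes}
\label{sec:background}

We fix notation and state the known results that enter the proofs.
Unless another field is named, we work over $\CC$ and cohomology is
singular cohomology. We write $\TT^k=(\CC^*)^k$, and $\PP(E)$ is the
space of lines in $E$. We begin with spinors in dimension eight;
references are~\cite{Ch} and~\cite[\S 20]{FuHa}.

\begin{construction}
\label{constr:spin}
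Let $V=\CC^8$ have the basis $e_{\pm1},\ldots,e_{\pm4}$ and the
symmetric bilinear form with $\bangle{e_i,e_j}=1$ for $i=-j$ and
$\bangle{e_i,e_j}=0$ otherwise. Set $G:=\Spin(V)$ and let
$T\subseteq G$ be the maximal torus acting diagonally on $V$. We
denote the weight of $e_{\pm j}$ by $\pm\varepsilon_j$. The \emph{half
spin representation} $S$ is the eight-dimensional $G$-module with the
weights
$$
\tfrac12(\pm\varepsilon_1\pm\varepsilon_2\pm\varepsilon_3\pm\varepsilon_4),
\qquad
\text{with an even number of minus signs}.
$$
It carries an invariant nondegenerate quadratic form $\nu$. Clifford
multiplication $(w,s)\mapsto w\cdot s$ maps $V\times S$ equivariantly
to the other half spin representation. The following holds.
\begin{enumerate}
\item[(i)]
The group $G$ acts faithfully on $V\oplus S$, and its center consists
of the four pairs of scalars $(\pm1,\pm1)$.
\item[(ii)]
For $1\le j\le 4$, we have $e_j\cdot s=0$ if and only if all weights
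occurring in $s$ have $j$-th sign plus, and $e_{-j}\cdot s=0$ if and
only if all have $j$-th sign minus.
\item[(iii)]
The group $G$ is transitive on the isotropic lines of $V$. It moves
any totally isotropic subspace into one of the two spaces
$\lin(e_1,e_2,e_3,e_{\pm4})$.
\item[(iv)]
For $s\ne0$ with $\nu(s)=0$, the space
$W_s:=\{w\in V;\ w\cdot s=0\}$ satisfies $W_s=W_s^\perp$. There is an
equivariant homogeneous quadratic map
$$
S \ \to \ {\textstyle\bigwedge^4}V^*,
\qquad
s \ \mapsto \ \omega_s,
$$
such that, for these $s$, the form $\omega_s$ is the pullback of a
nonzero four-form on $V/W_s$.
\end{enumerate}
Concerning~(iv), the spinors in question form the orbit of a highest
weight vector, for which $W_s=\lin(e_1,\ldots,e_4)$. The map $\omega$
comes from projecting $\Sym^2S$ onto its highest weight component,
which is the submodule of $\bigwedge^4V\cong\bigwedge^4V^*$ generated
by $e_1\wedge\ldots\wedge e_4$.
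\end{construction}

\begin{construction}
\label{constr:git}
See~\cite[Sec.~2]{Ki} and~\cite{Lu}. Let $H$ be a connected reductive
group and $\bar Y$ a finite-dimensional $H$-module with only constant
invariant functions. A polynomial $f$ on $\bar Y$ is
\emph{semiinvariant of degree $w$}, for a character $w$ of $H$, if
$f(h\cdot y)=w(h)f(y)$ always holds. A point is \emph{$w$-semistable}
if some semiinvariant of degree $kw$ with $k>0$ does not vanish there.
The set $\hat Y$ of these points has a good quotient
$$
p\colon \hat Y \ \to \ Y \ := \ \hat Y\quot H,
$$
and $Y$ is projective. For $f$ of degree $w$, the set $\{f\ne0\}$ is
the preimage of an affine open subset of $Y$. Each fiber of $p$
contains a unique closed orbit, and this orbit has reductive isotropy
groups.

The \emph{free part} $Y^\circ\subseteq Y$ consists of the points whose
closed orbit has trivial isotropy groups. By Luna's slice theorem,
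$Y^\circ$ is open and smooth, and
$\hat Y^\circ:=p^{-1}(Y^\circ)\to Y^\circ$ is a principal $H$-bundle.
Its classifying map $Y^\circ\to BH$ has homotopy fiber $\hat Y^\circ$.
Each $H$-module defines a vector bundle on $Y^\circ$. In particular, a
character $w$ defines a line bundle $L(w)$, and semiinvariants of
degree $w$ are sections of it. The tangent bundle of $Y^\circ$ is the
quotient of the bundle defined by $\bar Y$ by the one defined by the
adjoint representation. The latter has trivial determinant, so the
anticanonical bundle of $Y^\circ$ is $L(\det\bar Y)$.
\end{construction}

We turn to topology. A map is \emph{$k$-connected} if it is bijective
on $\pi_i$ for $i<k$ and surjective on $\pi_k$. It then induces
isomorphisms on $H^i$ for $i<k$, with any constant coefficients.

\begin{definition}
The \emph{defect} of a morphism $\varphi\colon U\to\PP_N$ on an
irreducible variety $U$ is
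$\delta(\varphi):=\dim(U\times_{\PP_N}U)-\dim(U)$.
\end{definition}

Thus $\delta(\varphi)$ is the maximum of the numbers
$2k+\phi(k)-\dim(U)$, where $\phi(k)$ is the dimension of the set of
points of $\PP_N$ with a $k$-dimensional fiber. It is at most the
largest fiber dimension. We use the relative Lefschetz theorem with
large fibers in the following weakened form. The morphism need not be
proper.

\begin{theorem}[{\cite[Part~II, Sec.~1.1]{GoMa}}]
\label{thm:GM}
Let $U$ be a smooth irreducible variety, $\varphi\colon U\to\PP_N$ a
morphism and $\Lambda\subseteq\PP_N$ a general linear subspace of
codimension~$c$. Then the inclusion $\varphi^{-1}(\Lambda)\to U$ is
$(\dim(U)-c-\delta(\varphi))$-connected.
\end{theorem}

For an integral or $2$-adic class $u$, we denote by $\Sq^3(u)$ the
third Steenrod square of its reduction modulo two.

\begin{remark}
\label{rem:BG}
See~\cite{Th,Qu}. The space $BG$ is $3$-connected and
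$H^4(BG,\ZZ)\cong\ZZ$ has a generator $u_0$ with $2u_0=p_1=-c_2(V)$.
Modulo two, $u_0$ is the Stiefel--Whitney class $\mathrm{w}_4$. As
$\mathrm{w}_1$, $\mathrm{w}_2$, $\mathrm{w}_3$ vanish on $BG$, Wu's
formula gives
$$
\Sq^3(u_0) \ = \ \mathrm{w}_7 \ \ne \ 0 .
$$
To see $\mathrm{w}_7\ne0$, take the real regular representation of
$(\ZZ/2\ZZ)^3$. It has $\mathrm{w}_1=\mathrm{w}_2=0$, and its class
$\mathrm{w}_7$ is the product of the seven nonzero linear forms in
$\FF_2[x,y,z]$.
\end{remark}

Steenrod squares also exist on \'etale cohomology with coefficients in
$\FF_2$. They commute with pullbacks, satisfy the Cartan formula and
agree with the topological ones over $\CC$; see~\cite{Ep,Ra}. The next
lemma is the obstruction of Atiyah and Hirzebruch~\cite{AtHi}. In
codimension two it has a short proof, which we include in order to
cover positive characteristic.

\begin{lemma}
\label{lem:AH}
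Let $X$ be a smooth projective variety over an algebraically closed
field of characteristic different from two. Then $\Sq^3$ vanishes on
the class of every cycle of codimension two.
\end{lemma}

\begin{proof}
For a subvariety $W\subseteq X$ of codimension two, we have
$[W]=-c_2(\mathcal{O}_W)$, see~\cite[Ex.~15.3.1]{Fu}. So $[W]$ is an
integral polynomial in Chern classes of vector bundles. Pulling back
to a suitable iterated flag bundle is injective on cohomology modulo
two and turns $[W]$ into a sum of products $xy$ of divisor classes.
Divisor classes lift to $\ZZ/4\ZZ$ and thus are annihilated by
$\Sq^1$. They are annihilated by $\Sq^3$ for degree reasons. The
Cartan formula gives $\Sq^3(xy)=0$.
\end{proof}

\begin{theorem}[{\cite[Thm.~1.1]{CTVo}}]
\label{thm:CTV}
If $X$ is a smooth complex projective variety with $\CH_0(X)=\ZZ$,
then $Z^4(X)$ is isomorphic to $H^3_{\mathrm{nr}}(X,\QQ/\ZZ)$.
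\end{theorem}

\section{Spinor complete intersections}
\label{sec:constr}

We construct the ambient quotient and the Fano manifolds inside it.
Their properties are stated in Proposition~\ref{prop:ambient} and
Theorem~\ref{thm:X}, and the proofs follow in
Section~\ref{sec:proofs}. From now on, $m\ge7$ is a fixed integer.

\begin{construction}
\label{constr:Y}
Let $H\subseteq\GL(V)\times\GL(S)$ be the connected reductive group of
all pairs $(t_1g,t_2g)$ with $g\in G$ and $t_1,t_2\in\CC^*$.
By~\ref{constr:spin}~(i), sending such a pair to $(t_1^2,t_2^2)$
gives an exact sequence
$$
1 \ \to \ G \ \to \ H \ \to \ \TT^2 \ \to \ 1 .
$$
In particular, $H$ has dimension $30$ and character group $\ZZ^2$.
Consider the $H$-module
$$
\bar Y \ := \ V^{m}\oplus S,
\qquad\qquad
\det\bar Y \ = \ (4m,4).
$$
We write its points as $(v,s)$ with $v=(v_1,\ldots,v_m)$. Set
$q_{ij}:=\bangle{v_i,v_j}$ and define two vector spaces of
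polynomials on $\bar Y$, where all indices run from $1$ to $m$:
$$
A \ := \ \lin(q_{ij}),
\qquad\qquad
B \ := \ \lin\bigl(\nu(s)q_{ij}q_{kl},\ \omega_s(v_i,v_j,v_k,v_l)\bigr).
$$
The elements of $A$ are semiinvariant of degree $w_A:=(1,0)$ and those
of $B$ of degree $w_B:=(2,1)$. Let $\hat Y\subseteq\bar Y$ be the open
set of points at which some element of $A$ and some element of $B$ do
not vanish.
\end{construction}

\begin{proposition}
\label{prop:ambient}
In the setting of Construction~\ref{constr:Y}, the following holds.
\begin{enumerate}
\item[(i)]
The set $\hat Y$ is the set of $(w_A+w_B)$-semistable points. On the
projective variety $Y:=\hat Y\quot H$, the spaces $A$ and $B$ define a
finite morphism
$$
(\alpha,\beta)\colon Y \ \to \ \PP(A^*)\times\PP(B^*).
$$
\item[(ii)]
The set $Y\setminus Y^\circ$ has dimension at most $4m-7$.
\item[(iii)]
The set $\bar Y\setminus\hat Y^\circ$ has codimension at least five in
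$\bar Y$. In particular, $Y$ has dimension $8m-22$.
\end{enumerate}
\end{proposition}

\begin{construction}
\label{constr:X}
Choose general $g_1,g_2,g_3\in B$ and then general
$f_1,\ldots,f_{4m-9}\in A$. Regard the $g_j$ as sections of
$\beta^*\mathcal{O}(1)$ and the $f_i$ as sections of
$\alpha^*\mathcal{O}(1)$. Their common zero scheme is the \emph{spinor
complete intersection}
$$
X \ := \ \{g_1=g_2=g_3=f_1=\ldots=f_{4m-9}=0\} \ \subseteq \ Y .
$$
\end{construction}

\begin{theorem}
\label{thm:X}
Let $X$ arise from Construction~\ref{constr:X}. Then $X$ lies in
$Y^\circ$ and is a Fano manifold of dimension $4m-16$ with
anticanonical bundle $L(w_A+w_B)|_X$. The classifying map $X\to BH$ is
$8$-connected.
\end{theorem}

\begin{remark}
\label{rem:three}
The numbers in Construction~\ref{constr:X} come about as follows.
Proposition~\ref{prop:ambient}~(ii) calls for $4m-6$ equations. If we
take $b$ of them from $B$ and the others from $A$, then the
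anticanonical bundle is given by the character
$$
(4m,4)-(4m-6-b)\,w_A-b\,w_B \ = \ (b-2)\,w_A+(4-b)\,w_B .
$$
This does not depend on $m$, and both coefficients are positive
precisely for $b=3$.
\end{remark}

\section{Proofs to Section~\ref{sec:constr}}
\label{sec:proofs}

We first determine the semistable points and their isotropy, which
gives Proposition~\ref{prop:ambient}. Then we bound the defects of
$\alpha$ and $\beta$ and deduce Theorem~\ref{thm:X}.

\begin{lemma}
\label{lem:unstable}
For $(v,s)\in\bar Y$, the following statements are equivalent.
\begin{enumerate}
\item[(i)]
The point $(v,s)$ is not $(w_A+w_B)$-semistable.
\item[(ii)]
The point $(v,s)$ does not belong to $\hat Y$.
\item[(iii)]
At least one of the following holds:
\begin{enumerate}
\item[(a)] $s=0$,
\item[(b)] the span $\lin(v)$ of $v_1,\ldots,v_m$ is totally isotropic,
\item[(c)] there is an isotropic vector $0\ne w\in\lin(v)^\perp$ with
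$w\cdot s=0$.
\end{enumerate}
\end{enumerate}
\end{lemma}

\begin{proof}
The product of an element of $A$ and an element of $B$ has degree
$w_A+w_B$. Thus (i) implies~(ii).

Assume that (ii) holds and that (a) and~(b) fail. Then some $q_{ij}$
is nonzero at $(v,s)$, so all of $B$ vanishes there. This means that
$\nu(s)=0$ and that $\omega_s$ restricts to zero on $\lin(v)$.
By~\ref{constr:spin}~(iv), we have $\lin(v)+W_s\ne V$. Any nonzero
vector $w$ orthogonal to this sum lies in $W_s^\perp=W_s$ and thus
satisfies~(c).

We show that (iii) implies~(i). Let $f$ be semiinvariant of degree
$(3k,k)$ with $k>0$. Then $f$ is $G$-invariant, homogeneous of degree
$6k$ in $v$ and homogeneous of degree $2k$ in $s$. We have to show
$f(v,s)=0$. This is clear in case~(a). In the other cases we use
one-parameter subgroups $\lambda$ of $T$. These correspond to the
integral vectors with even coordinate sum, the coordinates being the
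pairings with $\varepsilon_1,\ldots,\varepsilon_4$.

In case~(b), we may assume $\lin(v)\subseteq\lin(e_1,e_2,e_3,e_{\pm4})$
and take $\lambda=(1,1,1,\pm1)$ with the same sign. Then
$\lambda(t)v=tv$, and all weights of $\lambda$ on $S$ are at least
$-2$. Hence
$$
f(v,s) \ = \ f(\lambda(t)v,\lambda(t)s)
\ = \ t^{2k}f\bigl(v,\,t^2\lambda(t)s\bigr)
$$
tends to zero for $t\to0$. In case~(c), we may assume $w=e_1$ and take
$\lambda=(2,0,0,0)$. No $v_i$ involves $e_{-1}$, so $\lambda(t)v$
converges for $t\to0$. By~\ref{constr:spin}~(ii), we have
$\lambda(t)s=ts$. Again $f(v,s)=0$ follows.
\end{proof}

Set $V_2:=\lin(e_1,e_{-1})$ and $V_4:=\lin(e_1,e_{-1},e_2,e_{-2})$.
Moreover, write $S=S'\oplus S''$, where $S'$ is the sum of the weight
spaces whose third and fourth signs agree and $S''$ is the sum of the
others.

\begin{lemma}
\label{lem:isotropy}
Every point of $\hat Y$ which is fixed by a semisimple element
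$1\ne h\in H$ has a $G$-translate in one of the three subspaces
$$
V_2^{m}\oplus S,
\qquad\qquad
V_4^{m}\oplus S',
\qquad\qquad
V_4^{m}\oplus S'' .
$$
\end{lemma}

\begin{proof}
Let $(v,s)$ be the point. After conjugation, we have $h=(t_1g,t_2g)$
with $g\in T$. Since some $q_{ij}$ is nonzero at $(v,s)$, we have
$t_1^2=1$. Multiplying $g$ by a central element, we achieve $t_1=1$.
Then $g$ fixes every $v_i$, and all weights occurring in $s$ take the
same value on $g$. Consider
$$
J \ := \ \{1\le j\le 4;\ \varepsilon_j(g)\ne1\}.
$$
The vectors $v_i$ lie in the span of the $e_{\pm j}$ with $j\notin J$.
The set $J$ is not empty. Otherwise $g$ is central, so $h$ is trivial
on $V$ and scalar on $S$, and $s\ne0$ forces $h=1$.

We make two observations on the weights occurring in $s$. First, for
$j\in J$, the vectors $e_j$ and $e_{-j}$ are orthogonal to $\lin(v)$.
By Lemma~\ref{lem:unstable}, neither of them annihilates $s$.
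By~\ref{constr:spin}~(ii), both signs occur at position $j$. Second,
no two weights of $s$ differ at exactly one position $j$ belonging to
$J$, because the quotient of their values on $g$ would be
$\varepsilon_j(g)^{\pm1}\ne1$.

Together, the two observations exclude $|J|=1$. The Weyl group
contains all permutations of the $\varepsilon_j$. So, for $|J|\ge3$,
we can move $v$ into $V_2^m$. For $|J|=2$, we may assume $J=\{3,4\}$.
Then $v\in V_4^m$, and the second observation gives $s\in S'$ or
$s\in S''$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ambient}]
The first statement of~(i) is contained in Lemma~\ref{lem:unstable}.
As $H$ contains the scalars, it has only constant invariants, and $Y$
is projective. The morphisms on $\hat Y$ given by $A$ and $B$ are
$H$-invariant and descend to $Y$. For $f\in A$ and $g\in B$, the
preimage of $\{f\ne0\}\times\{g\ne0\}$ under $(\alpha,\beta)$ is
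affine, because $fg$ has degree $w_A+w_B$. So $(\alpha,\beta)$ is
affine and proper, hence finite.

We prove~(ii). A non-trivial reductive group contains a non-trivial
semisimple element. Therefore, $Y\setminus Y^\circ$ is covered by the
images $p(E\cap\hat Y)$, where $E$ runs through the three subspaces of
Lemma~\ref{lem:isotropy}. The first subspace has dimension $2m+8$, and
the scalars $\TT^2\subseteq H$ preserve it and act freely on $\hat Y$.
Its image has dimension at most $2m+6$, and $2m+6\le 4m-7$ holds for
$m\ge7$.

The subspace $V_4^m\oplus S'$ has dimension $4m+4$. It is preserved by
the subgroup $\Gamma\subseteq H$ generated by the scalars,
$\Spin(V_4)$ and $\Spin(V_4^\perp)$. As a module over the last two
groups, $S'$ is the tensor product $\CC^2\otimes\CC^2$ of a half spin
representation of each. Let $(v,s)$ be a general point. Then $v$ spans
$V_4$, and thus $\Gamma\cdot v$ has dimension $1+6=7$. The scalars of
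$S$ and $\Spin(V_4^\perp)$ fix $v$ and act on $S'$ as $\GL(2)$ acts on
the second factor, so their orbit through $s$ has dimension four.
Hence $\Gamma\cdot(v,s)$ has dimension $11$, and the image of our
subspace has dimension at most $4m-7$. The same argument applies to
$S''$.

We prove~(iii). The rank of the matrix $(q_{ij})$ is constant on the
fibers of $p$, and by Lemma~\ref{lem:isotropy} it is at most four over
$Y\setminus Y^\circ$. Thus, by Lemma~\ref{lem:unstable}, each point
outside $\hat Y^\circ$ satisfies $s=0$, or Condition~(c) of that
lemma, or $\operatorname{rk}(q_{ij})\le4$. The first condition has
codimension eight. For Condition~(c), the line through $w$ varies in a
six-dimensional quadric, $s$ in the four-dimensional kernel of $w$ and
$v$ in $(w^\perp)^m$. This gives dimension at most $7m+10$, hence
codimension at least $m-2\ge5$.

Finally, assume $\operatorname{rk}(q_{ij})\le4$. On a subspace of $V$
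of dimension $d$, the bilinear form has rank at least $2d-8$, with
equality only if the orthogonal complement is totally isotropic. So
either $\lin(v)$ is the orthogonal complement of a totally isotropic
plane, or it lies in a five-dimensional subspace. The totally
isotropic planes depend on $9$ parameters and the five-dimensional
subspaces on $15$. The two cases thus have codimension at least
$2m-9\ge5$ and $3m-15\ge6$, respectively. In particular, $Y^\circ$ is
non-empty and has dimension $8m+8-30$.
\end{proof}

Neither $\alpha$ nor $\beta$ is finite, so the Lefschetz argument for
Theorem~\ref{thm:X} needs the following two estimates.

\begin{lemma}
\label{lem:beta}
The fibers of $\beta\colon Y^\circ\to\PP(B^*)$ have dimension at most
$4m-7$.
\end{lemma}

\begin{proof}
Let $D\subseteq Y^\circ$ be the zero set of $\nu(s)$. It is the common
zero set of the coordinates $\nu(s)q_{ij}q_{kl}$ of $\beta$ and hence
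a union of fibers of $\beta$. Outside $D$, these coordinates determine
the value of $\alpha$. So the fibers outside $D$ are finite by
Proposition~\ref{prop:ambient}~(i).

The group $\GL(m)$ acts on $V^m=V\otimes\CC^m$, commutes with $H$ and
preserves $A$ and~$B$. It thus acts on $Y^\circ$, preserves $D$, and
$\beta$ is equivariant. By~\ref{constr:spin}~(iv), the coordinates
$\omega_s(v_i,v_j,v_k,v_l)$ of a point of $D$ are the maximal minors
of the surjection $\CC^m\to V/W_s$ given by $v$. So $\beta$ maps $D$
to a Grassmannian of dimension $4m-16$, on which $\GL(m)$ acts
transitively. As $D$ has dimension at most $8m-23$, the fibers inside
$D$ have dimension at most $4m-7$.
\end{proof}

\begin{lemma}
\label{lem:alpha}
For general $g_1,g_2,g_3\in B$, let $U\subseteq Y^\circ$ be their
common zero set. Then we have
$$
\dim\bigl(U\times_{\PP(A^*)}U\bigr) \ \le \ 8m-21 .
$$
\end{lemma}

\begin{proof}
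We first bound the dimension of
$F:=Y^\circ\times_{\PP(A^*)}Y^\circ$. Endow $V\oplus V$ with the
difference of the bilinear forms of its two summands. Two tuples
$v,v'\in V^m$ have the same matrix $(q_{ij})$ if and only if the
vectors $(v_i,v_i')$ lie in a maximal totally isotropic subspace of
$V\oplus V$. These subspaces have dimension eight and depend on $28$
parameters. So the pairs $(v,v')$ in question form a set of dimension
at most $8m+28$. Rescaling $v'$ and adding two spinors, we see that
the preimage of $F$ in $\hat Y^\circ\times\hat Y^\circ$ has dimension
at most $8m+45$. Since $H\times H$ acts freely, we obtain
$$
\dim(F) \ \le \ 8m+45-60 \ = \ 8m-15 .
$$

Let $F_1\subseteq F$ consist of the pairs $(y,y')$ with
$\beta(y)=\beta(y')$ and let $F_2$ be its complement. As
$(\alpha,\beta)$ is finite, $F_1$ has dimension at most
$\dim(Y)=8m-22$. For $(y,y')\in F_2$, vanishing at $y$ and $y'$
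imposes six independent linear conditions on $(g_1,g_2,g_3)\in B^3$.
The incidence set in $F_2\times B^3$ thus has dimension at most
$8m-21+\dim(B^3)$. Its general fiber over $B^3$, which is
$F_2\cap(U\times U)$, has dimension at most $8m-21$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:X}]
The linear systems $A$ and $B$ have no base points on $Y$. So each of
the $4m-6$ general equations lowers the dimension of what is left of
$Y\setminus Y^\circ$. By Proposition~\ref{prop:ambient}~(ii), the
projective scheme $X$ lies in $Y^\circ$. Let $U\subseteq Y^\circ$ be
the zero scheme of $g_1,g_2,g_3$. By Bertini's theorem, $U$ and $X$
are smooth, and all their components have dimension $8m-25$ and
$4m-16$, respectively. Consider the maps
$$
X \ \longrightarrow \ U \ \longrightarrow \ Y^\circ
\ \longrightarrow \ BH .
$$
By Proposition~\ref{prop:ambient}~(iii), the space $\hat Y^\circ$ is
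obtained from a vector space by removing an algebraic set of real
codimension at least ten. So it is $8$-connected and the third map is
$9$-connected. By Lemma~\ref{lem:beta} and Theorem~\ref{thm:GM}, the
second map is $k$-connected for
$$
k \ = \ (8m-22)-3-(4m-7) \ = \ 4m-18 \ \ge \ 10 .
$$
In particular, $U$ is non-empty and irreducible. By
Lemma~\ref{lem:alpha}, the restriction of $\alpha$ to $U$ has defect
at most four. By Theorem~\ref{thm:GM}, the first map is $k$-connected
for
$$
k \ = \ (8m-25)-(4m-9)-4 \ = \ 4m-20 \ \ge \ 8 .
$$
Thus $X\to BH$ is $8$-connected, and $X$ is non-empty and irreducible.

On $Y^\circ$, the spaces $A$ and $B$ generate $L(w_A)$ and $L(w_B)$.
So these bundles equal $\alpha^*\mathcal{O}(1)$ and
$\beta^*\mathcal{O}(1)$. By Construction~\ref{constr:git} and
adjunction, the anticanonical bundle of $X$ is given by the character
$$
(4m,4)-(4m-9)\,w_A-3\,w_B \ = \ (3,1) \ = \ w_A+w_B .
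$$
It is the pullback of $\mathcal{O}(1,1)$ under the finite morphism
$(\alpha,\beta)$ and hence ample.
\end{proof}

\section{Cycles of codimension two}
\label{sec:cycles}

We compute the low degree cohomology of a spinor complete
intersection, decide which classes of degree four are algebraic and
derive the theorems of the introduction.

\begin{proposition}
\label{prop:cohom}
Let $X$ be a spinor complete intersection and $\mathcal{V}$ the vector
bundle on $X$ defined by the $H$-module $V$. Let $a,b\in H^2(X,\ZZ)$
be the first Chern classes of $L(w_A)$ and $L(w_B)$. Then
$H^1(X,\ZZ)$ and $H^3(X,\ZZ)$ vanish and $a,b$ form a basis of
$H^2(X,\ZZ)$. Moreover, $H^4(X,\ZZ)$ has a basis $a^2,ab,b^2,u$ with
$$
\Sq^3(u) \ \ne \ 0,
\qquad\qquad
2u+c_2(\mathcal{V}) \ \in \ \ZZ a^2+\ZZ ab+\ZZ b^2 .
$$
The subgroup of algebraic classes has the basis $a^2,ab,b^2,2u$.
\end{proposition}

\begin{proof}
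The exact sequence of Construction~\ref{constr:Y} gives a fibration
$BH\to B\TT^2$ with fiber $BG$. The fiber is $3$-connected, and the
cohomology of the base is the symmetric algebra over the character
group $\ZZ^2$, placed in degree two. In the Serre spectral sequence,
the only differential that could be nonzero on $H^4(BG,\ZZ)$ ends in
$H^5(B\TT^2,\ZZ)=0$. So $BH$ and $B\TT^2$ have the same cohomology up
to degree three, and we have an exact sequence
$$
0 \ \to \ \Sym^2\ZZ^2 \ \to \ H^4(BH,\ZZ) \ \to \ H^4(BG,\ZZ) \ \to \ 0 .
$$
Let $u\in H^4(BH,\ZZ)$ map to the generator $u_0$ of
Remark~\ref{rem:BG}. Then $\Sq^3(u)$ is nonzero, as it restricts to
$\Sq^3(u_0)$, and $2u+c_2(V)$ restricts to zero. The characters
$w_A,w_B$ form a basis of $\ZZ^2$. By Theorem~\ref{thm:X}, pulling
back from $BH$ to $X$ is an isomorphism up to degree seven, with
coefficients in $\ZZ$ and in $\FF_2$. This proves all statements but
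the last. The classes $a^2,ab,b^2,2u$ are polynomials in Chern
classes, hence algebraic, and they span a subgroup of index two. By
Lemma~\ref{lem:AH}, the class $u$ is not algebraic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $n=4m-16$ with $m\ge7$ and let $X$ be a spinor complete
intersection of dimension $n$. It is Fano by Theorem~\ref{thm:X}. By
Proposition~\ref{prop:cohom}, it has Picard number two and the stated
cohomology groups, and twice any class in $H^4(X,\ZZ)$ is algebraic.
So all of $H^4(X,\ZZ)$ consists of Hodge classes and
$Z^4(X)\cong\ZZ/2\ZZ$.

Let $X'$ be smooth, projective and homotopy equivalent to $X$. From
$b_2(X')=2$ and $h^{1,1}(X')\ge1$, we get $h^{2,0}(X')=0$ by Hodge
symmetry. The products of classes of degree two thus give
$h^{2,2}(X')\ge3$. Because of $b_4(X')=4$, Hodge symmetry shows that
all classes of degree four are of type $(2,2)$. The class
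corresponding to $u$ is therefore an integral Hodge class on which
$\Sq^3$ does not vanish. By Lemma~\ref{lem:AH}, it is not algebraic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:families}]
Let $X$ be a spinor complete intersection of dimension twelve and
consider the Fano manifold $X^r\times\PP_{n-12r}$. By
Proposition~\ref{prop:cohom} and the K\"unneth formula, its third
integral cohomology vanishes and all its classes of degree two and
four are Hodge classes. Moreover, with the pullbacks $u_1,\ldots,u_r$
of $u$ from the factors, the classes $\Sq^3(u_i)$ are linearly
independent over $\FF_2$.

The diffeomorphism type and the Hodge numbers are deformation
invariants. So these properties hold for every $X'$ as in the theorem.
In particular, the Brauer group of $X'$, which equals the torsion of
$H^3(X',\ZZ)$ because of $h^{2,0}(X')=0$, is trivial. By
Lemma~\ref{lem:AH}, the operation $\Sq^3$ induces a homomorphism
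$$
Z^4(X') \ \to \ H^7(X',\FF_2),
$$
and its image has dimension at least $r$. Fano manifolds are
rationally connected and this property is deformation invariant,
see~\cite[V.2.13, IV.3.11]{Ko2}. Thus $\CH_0(X')=\ZZ$ holds and
Theorem~\ref{thm:CTV} applies. Finally, a stably rational variety has
no unramified cohomology in positive degree~\cite{CTOj}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tate}]
Let $X_\CC$ be the product of a twelve-dimensional spinor complete
intersection and $\PP_{n-12}$. By Proposition~\ref{prop:cohom}, the
group $H^4(X_\CC,\ZZ)$ is free and contains a class $u$ with
$\Sq^3(u)\ne0$. A subgroup of index two is spanned by
$c_2(\mathcal{V})$ and products of first Chern classes of finitely
many line bundles.

Choose a finitely generated normal subring $R\subseteq\CC$ containing
$1/2$ over which $X_\CC$ has a smooth projective model with relatively
ample anticanonical bundle, such that $\mathcal{V}$ and these line
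bundles extend to the model. There are homomorphisms $R\to k$ for
$k=\overline{\QQ}$ and for $k=\overline{\FF}_p$ with $p$ outside a
finite set. Let $X_k$ be the corresponding fiber. It is a smooth Fano
variety.

The comparison theorem and smooth and proper base
change~\cite[III.3.12, VI.4.2]{Mi} identify the cohomology of $X_k$
with that of $X_\CC$, with coefficients in $\ZZ_2$ and in $\FF_2$. The
identification is composed of pullback maps and their inverses. So it
respects Chern classes and Steenrod squares. Consequently, the image
of the cycle class map contains a submodule of index two. The
reduction modulo two of an element of the image is the class of a
cycle, so by Lemma~\ref{lem:AH} the image does not contain $u$. Hence
it has index two.

The image is generated by finitely many cycles, all defined over some
finite extension of the prime field. So an open subgroup of the Galois
group fixes it. As $H^4_{\text{\'et}}(X_k,\ZZ_2(2))$ is torsion free,
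this subgroup fixes every class.
\end{proof}

\begin{remark}
We do not claim that twelve is the smallest dimension in which
Theorems~\ref{thm:main} to~\ref{thm:tate} hold, and the proof does not
determine the finite set of primes excluded in Theorem~\ref{thm:tate}.
\end{remark}

\end{document}
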